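\documentclass[12pt]{article}
\usepackage{indentfirst,amsfonts,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{pf}{\noindent{\bf Proof.}}
{\enspace\vrule height5pt depth0pt width5pt\medskip}
\def\M{{\mathcal M}}

\begin{document}

\centerline{{\large\bf THE DENSITY THAT FORCES A SUBDIVISION}}
\smallskip
\centerline{{\large\bf IS NOT COMPUTABLE}}
\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent
How large must the average degree of a graph be to force a subdivision of a given graph $H$?
Mader proved in 1967 that the answer is finite.
We prove that no algorithm can find it, even for connected $H$ and even up to a fixed additive error.
If the permitted error is part of the input, then this remains true for graphs $H$ of maximum degree at most $50$.
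The main step is an extremal theorem with no error term.
It shows that the bounded degree outcome of the structure theorems for excluded subdivisions can govern the extremal density of a single connected graph.
We combine it with the undecidability theorem behind the refutation of the Aldous--Lyons conjecture.
\end{abstract}

\section{Introduction}

All graphs in this paper are finite and simple.
We write $v(G)$ and $e(G)$ for the numbers of vertices and edges of $G$, and we call $e(G)/v(G)$ the {\em density} of a nonnull graph $G$.
An {\em $H$-subdivision} in $G$ is a subgraph isomorphic to a subdivision of $H$.
The extremal theory of subdivisions begins with the following theorem.

\begin{theorem}[Mader \cite{m67}]
For every graph $H$ there exists an integer $d$ such that every graph of average degree at least $d$ has an $H$-subdivision.
\end{theorem}

Let $d(H)$ be the least such nonnegative integer, and let $c(H)$ be the supremum of the densities of the graphs with no $H$-subdivision.
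Then $2c(H)\le d(H)\le 2c(H)+1$ when $H$ has an edge.
Mader \cite{m98} proved that $c(K_5)=3$.
Bollob\'as and Thomason \cite{bt}, and Koml\'os and Szemer\'edi \cite{ks}, proved that $c(K_t)=\Theta(t^2)$.
Haslegrave, Kim and Liu \cite{hkl} found $c(H)$ asymptotically for bipartite graphs $H$ of bounded degree with small separators.

For minors, the structure theory of Robertson and Seymour gives exact information about every instance of the corresponding problem.

\begin{theorem}[Kapadia and Norin \cite{kn}]\label{rational}
The limiting density of every proper minor-closed class of graphs is rational.
\end{theorem}

\noindent
Kapadia and Norin \cite[Question 7.2]{kn} asked whether that number can be computed from the excluded minors.

Graphs with no $H$-subdivision have a structure theory too, due to Grohe and Marx \cite{gm}, Dvo\v{r}\'ak \cite{d}, and Liu and Thomas \cite{lt}.
Roughly speaking, after a bounded number of vertices is deleted, each highly connected part of such a graph either is nearly drawn in a surface or behaves like a graph of bounded degree.
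Liu and Thomas obtained the optimal bound on that degree.
One might hope that a sufficiently refined version of this theory would determine $c(H)$.
Our objective is to prove that no effective method does.

\begin{theorem}\label{main}
For every constant $K$, there is no algorithm that, given a connected graph $H$, outputs a rational number within $K$ of $c(H)$.
In particular, the function $d(H)$ is not computable.
\end{theorem}

\begin{theorem}\label{main bounded}
There is no algorithm that, given a connected graph $H$ of maximum degree at most $50$ and a rational $\eta>0$, outputs a rational number within $\eta$ of $c(H)$.
\end{theorem}

Both theorems follow from one reduction from the halting problem (Theorem~\ref{reduction}).
They also show that nearly extremal graphs can be forced to be enormous.

\begin{corollary}
There is no computable function $f$ such that, for every connected graph $H$ with an edge, some graph on at most $f(v(H))$ vertices has no $H$-subdivision and has density at least $c(H)-1$.
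\end{corollary}

\begin{pf}
Otherwise we could find $c(H)$ to within $1$ by inspecting all graphs on at most $f(v(H))$ vertices, contrary to Theorem~\ref{main}.
\end{pf}

The main difficulty is that only one graph may be excluded.
A complicated graph $H$ is large, and then many dense graphs unrelated to its design have no $H$-subdivision.
The next theorem overcomes this.
Let $D\ge2$ be an integer, and let $\M$ be a finite set of connected graphs, each with at least one edge and with maximum degree at most $D$.
We define $\gamma^-(\M,D)$ to be the supremum of the densities of the graphs of maximum degree at most $D$ that contain no subdivision of a member of $\M$.
We define $\gamma^+(\M,D)$ in the same way, except that the members of $\M$ are only excluded as subgraphs.

\begin{theorem}\label{transfer}
Given $D$ and $\M$ as above, one can compute an integer $s$ and a connected graph $H$ of maximum degree at most $3D+2$ such that
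$$s-1+\gamma^-(\M,D)\ \le\ c(H)\ \le\ s-1+\gamma^+(\M,D).$$
\end{theorem}

\noindent
The lower bound comes from graphs that have maximum degree at most $D$ after $s-1$ vertices are deleted.
So the undecidability lies in the bounded degree outcome of the structure theorems.

Let us say which ingredients come from earlier work.
The source of undecidability is the theorem on subgroup tests by Bowen, Chapman, Lubotzky and Vidick \cite{bclv} and Bowen, Chapman and Vidick \cite{bcv}.
Theorem~\ref{transfer} is a sparse analogue of the method of decomposition families of Simonovits \cite{s}.
The role of vertex covers in extremal problems for sparse minors is known from \cite{clnwy,hnw,knq}.
Our critical graphs are a version of those of Mader \cite{m72}, and we obtain subdivisions from complete minors as in \cite[Lemma 3.2]{lt}.
For undecidability in dense extremal problems, see \cite{hn,ll}.

Here is the plan of the proof.
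Section~\ref{sec:tools} collects facts about density and linkages.
Section~\ref{sec:chain} constructs the graph $H$ of Theorem~\ref{transfer} and proves the lower bound.
Section~\ref{sec:cheap} shows how to embed one piece of $H$ at a small cost in density, and Section~\ref{sec:upper} completes the proof of Theorem~\ref{transfer}.
Section~\ref{sec:tests} restates subgroup tests in terms of graphs.
Section~\ref{sec:encode} proves Theorems~\ref{main} and~\ref{main bounded}, and Section~\ref{sec:remarks} discusses how far they can be improved.

\section{Density and linkages}\label{sec:tools}

We first state three known results.
Their proofs give thresholds that are computable from the parameters.
The same is true whenever we say ``sufficiently large'' below.

\begin{theorem}[\cite{kst,e}]\label{box}
For every integer $t\ge1$ and rational $\alpha>0$ there exists $n_0$ with the following property.
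Let $u\in\{2,3\}$, let $V_1,\dots,V_u$ be sets of size at least $n_0$, and let $E$ consist of at least an $\alpha$-fraction of $V_1\times\dots\times V_u$.
Then there are $t$-element sets $V_i'\subseteq V_i$ with $V_1'\times\dots\times V_u'\subseteq E$.
\end{theorem}

\noindent
In our applications the entries of each member of $E$ are pairwise adjacent vertices, so the sets $V_i'$ are disjoint.

\begin{theorem}[K\"uhn and Osthus \cite{ko}]\label{ko}
For all integers $t\ge2$ and $C\ge1$ and all sufficiently large $r$, every graph of average degree at least $r$ with no $K_{t,t}$ subgraph has a complete minor of order at least $Cr$.
\end{theorem}

A {\em separation} of $G$ is a pair $(A,B)$ of edge-disjoint subgraphs with union $G$.
Its {\em order} is $|V(A)\cap V(B)|$.

\begin{theorem}[{Robertson and Seymour \cite[(5.4)]{rs}}]\label{rs}
Let $Z\subseteq V(G)$, and fix a complete minor of $G$ of order at least $\frac32|Z|$.
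Assume that there is no separation $(A,B)$ of order less than $|Z|$ such that $Z\subseteq V(A)$ and some branch set is disjoint from $A$.
Then for every partition $Z_1,\dots,Z_p$ of $Z$ into nonempty sets there are disjoint connected subgraphs $T_1,\dots,T_p$ with $V(T_i)\cap Z=Z_i$.
\end{theorem}

Let $d\ge1$ be a real number and $k\ge1$ an integer.
A graph $G$ is {\em $(d,k)$-dense} if $v(G)\ge2k$ and $e(G)>d(v(G)-k)$.
Such a graph has average degree greater than $d$.
It is {\em $(d,k)$-critical} if no proper subgraph is $(d,k)$-dense.

\begin{lemma}\label{critical}
Let $G$ be $(d,k)$-critical with $v(G)>2k$.
Then $e(G)\le d\,v(G)$, every vertex has degree greater than $d$, and every separation of order at most $k$ has a side with fewer than $2k$ vertices.
If $d\ge2k$, then the assumption $v(G)>2k$ holds automatically, and $G$ is $k$-connected.
\end{lemma}

\begin{pf}
The first two statements follow by deleting an edge and a vertex, respectively.
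Suppose that both sides of a separation $(A,B)$ of order at most $k$ have at least $2k$ vertices.
Then both are proper subgraphs, so
$$e(G)\le d(v(A)+v(B)-2k)\le d(v(G)-k),$$
a contradiction.
Finally, $v(G)>d$, and a side that has a vertex outside the other side has more than $d$ vertices.
This gives the last statement.
\end{pf}

\begin{lemma}\label{sparse}
For all integers $t\ge2$ and $C\ge1$ and all sufficiently large integers $r$, the following holds.
If $G$ has density at least $r$ and no $K_{t,t}$ subgraph, then $G$ has an $H$-subdivision for every graph $H$ with at most $Cr$ vertices and maximum degree at most $C$.
\end{lemma}

\begin{pf}
Let $\ell=C(C+1)r$, and let $n_0$ be given by Theorem~\ref{box} for $t$ and $\alpha=1/(4C(C+1))$.
For large $r$, that theorem implies the following.
\begin{enumerate}
\item[(a)] Every subgraph of $G$ of average degree at least $r$ has at least $3\ell$ vertices.
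\item[(b)] If $|S|<2\ell$, then fewer than $n_0$ vertices have more than $r/2$ neighbors in $S$.
\end{enumerate}
By (a), $G$ is $(r,\ell)$-dense.
Let $J$ be an $(r,\ell)$-critical subgraph.
By (a), $v(J)\ge3\ell$, so Lemma~\ref{critical} applies to $J$.

Using (b), choose greedily $v(H)+n_0$ disjoint copies of $K_{1,C}$ in $J$.
They have fewer than $2\ell$ vertices in total.
By (b) again, we can keep $v(H)$ of them so that each vertex of their union $Z$ has at least $r/2\ge n_0$ neighbors in $J-Z$.
Note that $|Z|\le\ell$.

By Theorem~\ref{ko}, $J$ has a complete minor of order $3\ell$.
Suppose that $(A,B)$ is a separation of $J$ of the kind excluded in Theorem~\ref{rs}.
Every branch set meets $B$, so $v(B)\ge3\ell$, and hence $v(A)<2\ell$.
By (b), $|V(A)-V(B)|<n_0$.
Since the order is less than $|Z|$, some vertex of $Z$ is not in $B$.
All its neighbors are in $A$, so $v(A)\ge|Z|+n_0$.
But then the order exceeds $|Z|$, a contradiction.

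So Theorem~\ref{rs} applies.
Assign the stars to the vertices of $H$.
For each edge $uv$ of $H$, choose a pair consisting of a leaf of the star of $u$ and a leaf of the star of $v$, with all these pairs disjoint.
Partition $Z$ into these pairs and singletons.
The resulting connected subgraphs, together with the stars, contain an $H$-subdivision.
\end{pf}

\section{Gadgets, blocks and chains}\label{sec:chain}

Until the end of Section~\ref{sec:upper} we fix $D$ and $\M$ as in Theorem~\ref{transfer}, and we write $\gamma=\gamma^+(\M,D)$.
Let $\M'=\M\cup\{K_{1,D+1}\}$, and let $m$ be the largest number of vertices of a member of $\M'$.
Put
$$b=2D+1,\qquad q=mb,\qquad \Delta=3D+2.$$

For $M\in\M'$ we define the {\em $M$-gadget} as follows.
Take disjoint sets $X_1,\dots,X_m$ and $Y_1,\dots,Y_m$, all of size $b$ except that $|Y_1|=b-1$.
\begin{itemize}
\item For every $i$, join every vertex of $X_i$ to every vertex of $Y_i$.
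\item For every $i<m$, join one vertex $y_{i+1}\in Y_{i+1}$ to $D+1$ vertices of $X_i$.
\item Add a copy of $M$ whose vertices lie in distinct sets $X_i$ and were not used in the previous step.
\end{itemize}
Choose a vertex of $X_m$ outside the copy of $M$, and call it the {\em terminal}.
The gadget is connected.
It has $q$ {\em $X$-vertices} and $q-1$ {\em $Y$-vertices}.

\begin{lemma}\label{gadget}
Let $M\in\M'$, and let $A\subseteq V(G)$ be such that $G-A$ has maximum degree at most $D$ and no $M$-subdivision.
Then every subdivision of the $M$-gadget in $G$ contains at least $q$ vertices of $A$.
\end{lemma}

\begin{pf}
We identify the vertices of the gadget with the branch vertices.
Let $a_i$ be the number of vertices of $A$ in the subdivided complete bipartite graph between $X_i$ and $Y_i$.
Let $u\le v$ be the sizes of $X_i-A$ and $Y_i-A$, in some order.
If $u=0$, then $a_i\ge|Y_i|$.

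Assume that $u\ge1$.
Each of the $u$ vertices sends $v$ paths to the other $v$ vertices, and all but at most $D$ of those paths have an internal vertex in $A$.
Hence
$$a_i\ge b+|Y_i|-\bigl(u+v-u\max\{v-D,0\}\bigr).$$
The expression in parentheses is at most $2D$ if $v\le D$, and at most $D+1$ otherwise.
So $a_i\ge|Y_i|+1$.

Suppose that the subdivision has at most $q-1=\sum_i|Y_i|$ vertices in $A$.
Then its intersection with $A$ consists precisely of one of the sets $X_i,Y_i$ for each $i$, and this set has size $|Y_i|$.
For $i=1$ it is therefore $Y_1$.
If it is $Y_i$ for some $i<m$, then $y_{i+1}$ has $D+1$ neighbors in $G-A$.
So $y_{i+1}\in A$, and the next set is $Y_{i+1}$.
By induction no $X$-vertex is in $A$.
Thus $G-A$ has an $M$-subdivision, a contradiction.
\end{pf}

Let $e_0=\sum_{M\in\M}e(M)$.
We define the following constants:
$$\theta=\frac1{2\Delta},\qquad \rho_0=\frac{\theta}{48},\qquad g=|\M|+e_0+1+\frac{10}{\rho_0},$$
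$$\tau=gq,\qquad k=3\tau,\qquad \beta=\frac1{100\Delta\tau}.$$

A {\em block} is obtained from $g$ disjoint gadgets by adding a path on their terminals.
There is one $M$-gadget for each $M\in\M$, and all the others are $K_{1,D+1}$-gadgets.
The path starts at the terminal of a $K_{1,D+1}$-gadget, which we call the {\em root} of the block.
The {\em chain} $H_N$ is obtained from $N$ disjoint blocks by adding a path on their roots.
It is connected and has maximum degree at most $\Delta$.
The graph $H$ of Theorem~\ref{transfer} will be $H_N$ for a large $N$, and $s$ will be $N\tau$.

\begin{lemma}\label{lower}
$c(H_N)\ge N\tau-1+\gamma^-(\M,D)$ for every $N\ge1$.
\end{lemma}

\begin{pf}
Let $G'$ have maximum degree at most $D$ and contain no subdivision of a member of $\M$.
Take $n$ disjoint copies of $G'$, and join all their vertices to $N\tau-1$ new vertices.
The members of $\M'$ are connected, and $H_N$ contains $Ng$ disjoint gadgets.
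So by Lemma~\ref{gadget} the resulting graph has no $H_N$-subdivision.
Its density tends to $N\tau-1+e(G')/v(G')$ as $n\to\infty$.
\end{pf}

A block has $\tau$ $X$-vertices and $\tau-g$ $Y$-vertices, and the $Y$-vertices are pairwise nonadjacent.
At most $g(m(D+1)/2+1)\le\tau/2$ edges join two $X$-vertices.
Apart from the $e_0$ edges in the copies of the members of $\M$, these edges form a forest.
We will use two subdivisions of the block.
\begin{itemize}
\item $B_2$ is obtained by subdividing once every edge between $X$-vertices.
It is bipartite, with one class of size $\tau$ and the other of size at most $3\tau/2$.
\item $B_3$ is obtained by subdividing once each of the $e_0$ edges above.
It has a $3$-coloring in which two classes have total size $\tau$ and the third has size $\tau-g+e_0$.
\end{itemize}

\section{Finding cheap blocks}\label{sec:cheap}

We will embed the blocks of a chain one at a time, and we can afford to lose $\tau$ in density for each of them.
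In this section we show that we lose less, unless the host graph resembles the graphs used for Lemma~\ref{lower}.

Let $G$ be $(d,k)$-critical with $n$ vertices.
The {\em weight} of a vertex $v$ is $w(v)=(\deg(v)-d)/n$.
A {\em cheap block} is a subgraph isomorphic to $B_2$ or $B_3$ whose vertices have total weight at most $\tau-10$.
We define $A(G)$ to be the set of vertices of degree at least $(1-\theta)n$.

\begin{lemma}\label{cheap}
There exists an integer $t'$, computable from $\tau$, such that the following holds for all sufficiently large $d$.
If $G$ is $(d,k)$-critical and $r\in V(G)$, then either
\begin{enumerate}
\item $G$ has a cheap block that does not contain $r$, or
\item $v(G)>d/\rho_0$, and $G-A(G)$ has no $K_{t',t'}$ subgraph.
\end{enumerate}
\end{lemma}

\begin{pf}
Let $n=v(G)$, $\rho=d/n$ and $t=2\tau$.
By Lemma~\ref{critical}, all weights lie between $0$ and $1-\rho$, and the average degree is at most $2d$.
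We will embed $B_2$ in $K_{t,t}$ or $B_3$ in $K_{t,t,t}$, and there is always room to avoid $r$.
Note that $\tau\rho_0\ge20$.

First assume that $\rho\ge\rho_0$.
Call a vertex {\em light} if its degree is at most $(2+1/\tau)d$, that is, if its weight is at most $(1+1/\tau)\rho$.
At least $n/(2\tau+1)$ vertices are light.
So there are at least $\rho_0n^2/(2\tau+1)$ ordered pairs $(x,y)$ of adjacent vertices with $y$ light.
Call such a pair {\em thick} if $x$ and $y$ have more than $\rho_0n/2$ common neighbors, and {\em thin} otherwise.

Suppose that at least half of these pairs are thick.
Then at least $\rho_0^2n^3/(8\tau+4)$ triples $(x,x',y)$ form a triangle with $y$ light.
By Theorem~\ref{box}, $G$ contains a $K_{t,t,t}$ with one class light.
Embed $B_3$ with its third class in the light class.
Its weight is at most
$$\tau(1-\rho)+(\tau-g+e_0)(1+1/\tau)\rho\ \le\ \tau-(g-e_0-1)\rho\ \le\ \tau-10.$$

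Suppose instead that at least half of the pairs are thin.
By Theorem~\ref{box} there are $t$-element sets $V_1,V_2$ such that every pair in $V_1\times V_2$ is thin.
Let $y$ be a vertex of largest weight in $V_2$.
Then $w(y)\le2\rho$.
For $x\in V_1$ we have $\deg(x)+\deg(y)\le(1+\rho_0/2)n$, and so $w(x)\le1+\rho_0/2-2\rho-w(y)$.
Embed $B_2$ with its $X$-vertices in $V_1$.
Its weight is at most
$$\tau\bigl(1+\rho_0/2-2\rho-w(y)\bigr)+\tfrac32\tau w(y)\ \le\ \tau(1+\rho_0/2-\rho)\ \le\ \tau-10.$$
So the first conclusion holds when $\rho\ge\rho_0$.

Now assume that $\rho<\rho_0$.
Let $A'$ be the set of vertices outside $A(G)$ of degree at least $n/4$.
Let $n_0$ be given by Theorem~\ref{box} for $t$ and $\alpha=1/8$.
Fewer than $n/8$ vertices have degree greater than $16d$.
So every vertex of $A'$ has at least $n/8$ neighbors of weight at most $16\rho_0=\theta/3$.
If $|A'|\ge n_0$, then there is a $K_{t,t}$ with one class in $A'$ and the other consisting of such vertices.
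It contains a copy of $B_2$ of weight at most
$$\tau(1-\theta)+\tau\theta/2\le\tau-10.$$
If $G-(A(G)\cup A')$ contains $K_{t,t}$, then it contains a copy of $B_2$ of weight at most $5\tau/8\le\tau-10$.
If neither happens, then the second conclusion holds with $t'=t+n_0$.
\end{pf}

The next lemma removes a cheap block and keeps a path along which the chain can be continued.

\begin{lemma}\label{remove}
Let $d$ be sufficiently large, let $G$ be $(d,k)$-critical, and let $r\in V(G)$.
Let $U$ be a cheap block with root $p$ that does not contain $r$.
Then there are a $(d-\tau+3,k)$-critical subgraph $G'$ of $G-V(U)-r$ and a path $P$ from $r$ to a vertex $r'$ of $G'$, such that $V(P\cap U)=\{p\}$ and $V(P\cap G')=\{r'\}$.
\end{lemma}

\begin{pf}
Let $n=v(G)$.
Since $G$ is $k$-connected and $v(U)\le5\tau/2$, the graph $G-(V(U)-\{p\})$ has a cycle through $r$ and $p$.
Let $C$ be a shortest one.
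It is the union of two paths $P_1=x_0x_1\dots$ and $P_2=y_0y_1\dots$ from $r$ to $p$.

\medskip\noindent{\bf Claim 1:}
At most $6n$ edges have an end in $C$ and no end in $U$.

\noindent{\bf Proof of Claim 1:}
By the minimality of $C$, a vertex outside $U\cup C$ has at most three neighbors on each of $P_1$ and $P_2$.
Also every chord of $C$ joins an internal vertex $x_i$ of $P_1$ to an internal vertex $y_j$ of $P_2$.
Suppose that $x_iy_j$ and $x_{i'}y_{j'}$ are chords with $i'\ge i+2$ and $j'\le j-2$.
Then the paths $r\dots x_iy_j\dots p$ and $r\dots y_{j'}x_{i'}\dots p$ form a shorter cycle, a contradiction.
So there are at most two chords for each value of $i+j$.
Hence $V(C)$ spans at most $3v(C)$ edges, and the claim follows.
$\Box$
\medskip

Let $G_1=G-V(U\cup C)$.
The degrees of the vertices of $U$ sum to at most $d\,v(U)+(\tau-10)n$.
Since $n>d$ is large,
$$e(G_1)>d(n-v(U)-k)-(\tau-4)n\ \ge\ (d-\tau+3)(n-v(U)-k).$$
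In particular $v(G_1)\ge2k$, and $G_1$ is $(d-\tau+3,k)$-dense.
Let $G'$ be a $(d-\tau+3,k)$-critical subgraph of $G_1$.

The graph $G-V(U)-r$ is connected.
Let $Q$ be a shortest path in it from $V(C)-\{r,p\}$ to $V(G')$.
By symmetry we may assume that $Q$ starts on $P_2$.
Let $P$ follow $P_1$ from $r$ to $p$, then $P_2$ back to the start of $Q$, and then $Q$.
\end{pf}

\section{Excluding a subdivision of a chain}\label{sec:upper}

When no cheap block is available, we embed the rest of the chain at once.
This is the only step where $\gamma$ matters.

\begin{lemma}\label{finish}
Let $d$ be sufficiently large, and let $G$ be $(d,k)$-critical with $v(G)>d/\rho_0$.
Assume that every nonnull subgraph of $G-A(G)$ has density at most $\beta d$.
Then the following hold for every integer $N\ge1$.
\begin{enumerate}
\item If $d\ge N\tau-1+\gamma$, then $G$ has an $H_N$-subdivision.
\item If $d\ge N\tau+2+\gamma$ and $r\in V(G)$, then $G$ has an $H_N$-subdivision and a path from $r$ to its first root that contains no other vertex of the subdivision.
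\end{enumerate}
\end{lemma}

\begin{pf}
Let $n=v(G)$, $A=A(G)$, $a=|A|$ and $s=N\tau$.
Since $e(G)\le dn$, we have $a\le3d$.
At most $an-a^2/2$ edges have an end in $A$, so
$$\beta dn\ \ge\ e(G-A)\ >\ (d-a)n+a^2/2-dk.$$
For large $d$ it follows that $d-a\le2\beta d$.
Hence $a\ge d/2$ and
\begin{equation}\label{eq:rest}
e(G-A)>(d-a)n+d^2/10.
\end{equation}

For the first statement, choose any $r\in A$.
For either statement, let $P$ be a shortest path from $r$ to $A$, and let $p$ be its end in $A$.
Every vertex has at most three neighbors on $P$.
So the degrees of the vertices of $P$ sum to at most $3n$, and $v(P)\le3n/d$.
Let $G'=G-(A\cup V(P))$.
In the first statement $G'=G-A$.

Put $j=\max\{s-a,0\}$.
This is the number of $X$-vertices of $H_N$ for which there is no room in $A$.
Since $s\le d+1$, we have $j\le3\beta d$.
If $j\ge1$, then $d\le2a<2N\tau$.
So $j<N$ in any case.

Call a vertex of $G'$ {\em typical} if it has at most $a/(2\Delta)$ non-neighbors in $A$.
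A {\em substitute} is a subgraph of $G'$ of one of the following two kinds.
\begin{itemize}
\item A star with $b$ leaves, all of them typical.
\item A graph on $q$ typical vertices, consisting of a copy of some $M\in\M'$ and isolated vertices.
\end{itemize}
Every substitute has at most $q$ vertices.

\medskip\noindent{\bf Claim 1:}
There are $j$ disjoint substitutes.

\noindent{\bf Proof of Claim 1:}
We may assume that $j\ge1$, and so $a\le s-1\le d$.
By (\ref{eq:rest}) and the assumption on $d$, in both statements
\begin{equation}\label{eq:prime}
e(G')>(j-1+\gamma)n+d^2/10.
\end{equation}
Let $Z$ be the set of vertices of $G'$ with at least $2qj$ typical neighbors.
If $|Z|\ge j$, then we find $j$ disjoint stars greedily.
So we may assume that $|Z|<j$.

Let $U$ be the set of vertices of $G'$ that are not typical.
Every vertex of $U$ has degree greater than $d$ in $G$, and hence has more than $d/(2\Delta)-3$ neighbors in $G'$.
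So every vertex of $U-Z$ has more than $d/(2\Delta)-3-2qj>4\beta d$ neighbors in $U$.
But $U$ spans at most $\beta d|U|$ edges.
Therefore $|U-Z|\le|U|/2$, and $|U|<2j$.

Take a maximal family of disjoint copies of members of $\M'$ in $G'-(Z\cup U)$.
Suppose that it has at least $j-|Z|$ members.
Then we extend $j-|Z|$ of them to disjoint substitutes in $G'-(Z\cup U)$, choose greedily a star at each vertex of $Z$, and are done.

Otherwise, let $T$ consist of $U-Z$ and the vertices of the family.
Then $|T|\le(q+2)j$, and every vertex of $T$ has at most $(2q+2)j$ neighbors in $G'$.
The graph $G'-(Z\cup T)$ contains no member of $\M'$ as a subgraph, so it has at most $\gamma n$ edges.
Hence
$$e(G')\le(j-1)n+8q^2j^2+\gamma n.$$
Since $8q^2j^2\le72q^2\beta^2d^2<d^2/10$, this contradicts (\ref{eq:prime}).
$\Box$
\medskip

We now define sets $S,X^*\subseteq V(H_N)$ and embed $S$ in $G'$.
Initially $S$ is empty and $X^*$ is the set of all $s$ $X$-vertices.
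Assign the $j$ substitutes to distinct blocks other than the first, and do the following for each of them.
\begin{itemize}
\item Suppose that the substitute is a star.
In some gadget of its block, choose a vertex $x\in X_m$ whose neighborhood is $Y_m$.
Embed $x$ at the center and $Y_m$ at the leaves.
Add $\{x\}\cup Y_m$ to $S$, and remove $x$ from $X^*$.
\item Suppose that the substitute is of the second kind, with a copy of $M$.
Choose an $M$-gadget of its block that does not contain the root.
Embed the $X$-vertices of this gadget onto the substitute, and add them to $S$.
In $X^*$, replace them by the $Y$-vertices of the gadget.
\end{itemize}
Each step decreases $|X^*|$ by one, so in the end $|X^*|\le a$.
All edges of $H_N$ within $S$ have been embedded.
Every vertex of $S$ with a neighbor outside $S$ is embedded at a typical vertex, and all such neighbors belong to $X^*$.
The vertices outside $S\cup X^*$ have all their neighbors in $X^*$.

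Next we embed $X^*$ in $A$.
The first root has no neighbor in $S$, and we embed it at $p$.
At most $\Delta qj<d/4-1$ vertices of $X^*$ have a neighbor in $S$.
Any $\Delta$ typical vertices have at least $a/2\ge d/4$ common neighbors in $A$.
So these vertices can be embedded greedily, together with their edges to $S$.
We embed the rest of $X^*$ at arbitrary unused vertices of $A$.

Finally, subdivide once every edge within $X^*$.
The resulting graph has at most $3s\le4d$ vertices.
Each vertex not yet embedded has at most $\Delta$ neighbors, all embedded in $A$.
Any $\Delta$ vertices of $A$ have at least $(1-\Delta\theta)n=n/2$ common neighbors, and $n/2>a+v(P)+4d$.
So the remaining vertices can be embedded greedily in $G'$.
The subdivision meets $P$ only in $p$.
\end{pf}

\noindent{\bf Proof of Theorem~\ref{transfer}.}
Let $N$ be sufficiently large, and put $H=H_N$ and $s=N\tau$.
The lower bound is Lemma~\ref{lower}.
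For the upper bound, suppose that $G$ has density greater than $s-1+\gamma$ and no $H_N$-subdivision.
For $0\le i\le N$ let
$$d_i=(N-i)\tau-1+\gamma+3i.$$
Then $d_i\ge N$, so every $d_i$ is large enough for the preceding lemmas.

We construct $(d_i,k)$-critical subgraphs $G_i$ of $G$ and vertices $r_i\in V(G_i)$.
For $i\ge1$ we also construct an $H_i$-subdivision disjoint from $G_i$, and a path from its last root to $r_i$ that has no other vertex in the subdivision or in $G_i$.
For $i=N$ this will be a contradiction.
The graph $G$ is $(d_0,k)$-dense, so $G_0$ exists, and we choose $r_0$ arbitrarily.

Let $i<N$, and apply Lemma~\ref{cheap} to $G_i$ and $r_i$.
If there is a cheap block that does not contain $r_i$, then Lemma~\ref{remove} provides the objects for $i+1$.
So suppose that the second conclusion of Lemma~\ref{cheap} holds.
We have $v(H_N)\le2\tau N\le2\tau d_i$.
By Lemma~\ref{sparse}, applied with $t'$, $C=4\tau/\beta$ and $r=\lfloor\beta d_i\rfloor$, no subgraph of $G_i-A(G_i)$ has density greater than $\beta d_i$.
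So Lemma~\ref{finish} applies to $G_i$.

If $i=0$, then its first statement gives an $H_N$-subdivision.
If $i\ge1$, then $d_i\ge(N-i)\tau+2+\gamma$.
Its second statement gives an $H_{N-i}$-subdivision in $G_i$ and a path from $r_i$ to the first root.
Together with the $H_i$-subdivision and its path to $r_i$, these form an $H_N$-subdivision.
In both cases we have a contradiction.
\enspace\vrule height5pt depth0pt width5pt

\section{Theorems on subgroup tests}\label{sec:tests}

In this section we state the undecidability theorem that we need, and we translate it into a statement about graphs of maximum degree four.

A {\em test} consists of integers $h\ge2$ and $\ell\ge1$ and a collection ${\mathcal A}$ of sets of words of length at most $\ell$ in the free group with generators $\sigma_1,\dots,\sigma_h$.
By an {\em action} we mean an action of this group on a finite nonempty set $\Omega$.
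A point $x\in\Omega$ {\em passes} the test if the set of words of length at most $\ell$ that fix $x$ belongs to ${\mathcal A}$.
Otherwise $x$ {\em fails}.

\begin{theorem}[\cite{bclv,bcv}]\label{bclv}
There is an algorithm that, given a Turing machine, outputs a test and a rational $\lambda\in(0,1)$ with the following properties.
\begin{enumerate}
\item If the machine halts, then in some action every point passes.
\item If the machine does not halt, then in every action at least a $\lambda$-fraction of the points fail.
\end{enumerate}
\end{theorem}

\noindent
In \cite{bclv} a test is a probability distribution on finitely many conditions of the above kind, and the gap is stated for the probability that a random point meets a random condition.
We obtain our form by letting a point pass when it meets all conditions of positive probability.

The {\em $R$-ball} at a vertex $v$ is the subgraph induced by the vertices at distance at most $R$ from $v$, rooted at $v$.
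In a graph of maximum degree at most four it has at most $5^R$ vertices.
We write $L(\Gamma)$ for the line graph of $\Gamma$.

\begin{lemma}\label{balls}
Given a Turing machine, one can compute an integer $R\ge1$, a rational $\delta\in(0,1)$ and a finite list of rooted graphs, called {\em legal}, such that the following hold.
\begin{enumerate}
\item If the machine halts, then there is a triangle-free cubic graph $\Gamma$ such that every $R$-ball of $L(\Gamma)$ is legal.
\item If the machine does not halt, then in every nonnull graph of maximum degree at most four, at least a $\delta$-fraction of the vertices have an $R$-ball that is not legal.
\end{enumerate}
\end{lemma}

\begin{pf}
Take the test and the number $\lambda$ from Theorem~\ref{bclv}.
Given an action on $\Omega$, form a cubic graph on $\Omega\times\{1,\dots,2h\}$ with the following labeled edges.
\begin{itemize}
\item For $i\le2h$, join $(x,i)$ to $(x,i+1)$ with label $i$, where $2h+1$ means $1$.
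\item For $i\le h$, join $(x,i)$ to $(\sigma_ix,h+i)$ with label $2h+i$.
\end{itemize}
Let $F$ be $K_{3,3}$ with one edge deleted.
Replace each edge with label $i$ by a string of $i$ copies of $F$, joined to each other and to the two old ends by single edges at the vertices of degree two.
The result $\Gamma_\Omega$ is cubic and triangle-free.
The {\em base vertex} of $x$ is the vertex of $L(\Gamma_\Omega)$ given by the edge at $(x,1)$ in the string with label $1$.

This construction can be reversed locally.
The triangles of $L(\Gamma_\Omega)$ correspond to the vertices of $\Gamma_\Omega$.
The edges of $\Gamma_\Omega$ that lie in $4$-cycles are exactly the edges of the copies of $F$.
So we can recognize the strings and their labels.
The three labels at $(x,i)$ are distinct and determine $i$.
Hence there is an integer $R_0$, computable from $h$, with the following properties.
\begin{itemize}
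\item Every vertex is within distance $R_0$ of a base vertex.
The base vertices of the points $\sigma_i^{\pm1}x$ are within distance $R_0$ of that of $x$.
\item Suppose that an isomorphism maps the $R_0$-ball at the base vertex of $x$ to an $R_0$-ball of some $L(\Gamma_{\Omega'})$.
Then the root of the latter is the base vertex of a point $x'$, and the base vertices of the points $\sigma_i^{\pm1}x$ are mapped to those of $\sigma_i^{\pm1}x'$, respectively.
\end{itemize}

Let $R=(\ell+1)R_0$ and $\delta=\lambda/(2\cdot25^R)$.
A rooted graph is legal if it is isomorphic to the $R$-ball at a vertex of some $L(\Gamma_\Omega)$ that is not the base vertex of a failing point.
Such a ball, and whether its root is such a base vertex, depend only on the points reached from one point by words of length at most $R+\ell+2$.
A partial injection of a finite set extends to a permutation.
So it suffices to consider $|\Omega|\le(2h+1)^{R+\ell+2}$, and the list is computable.
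The first statement follows from Theorem~\ref{bclv}.

Now let $\Lambda$ be a graph of maximum degree at most four.
Call a vertex legal if its $R$-ball is legal, and assume that fewer than $\delta v(\Lambda)$ vertices are not legal.
Let $\Omega$ be the set of legal vertices whose balls are those of base vertices.
For $v\in\Omega$ and $i\le h$, the ball at $v$ singles out a vertex $w$ as the image of $v$ under $\sigma_i$.
If $w$ is legal, then $w\in\Omega$, and the ball at $w$ singles out $v$ as the image of $w$ under $\sigma_i^{-1}$.
The same holds with $\sigma_i$ and $\sigma_i^{-1}$ exchanged.
We thus obtain $h$ partial injections of $\Omega$, and we extend them to permutations.

Call a vertex {\em safe} if all vertices within distance $R$ of it are legal.
Let $v\in\Omega$ be safe.
By induction on the length, every word of length at most $\ell$ moves $v$ as prescribed by the $R$-ball at $v$.
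So $v$ passes.
Fewer than $5^R\delta v(\Lambda)=\lambda v(\Lambda)/(2\cdot5^R)$ vertices are not safe.
Every safe vertex is within distance $R_0$ of $\Omega$, so $|\Omega|\ge v(\Lambda)/(2\cdot5^R)$.
Hence fewer than $\lambda|\Omega|$ points fail, and the machine halts.
\end{pf}

\section{Encoding tests by excluded subdivisions}\label{sec:encode}

We now turn Lemma~\ref{balls} into a gap between densities.
We use cliques that overlap in small sets, because a subdivision cannot pull such cliques apart without losing degree.

Fix a Turing machine, and let $R$, $\delta$ and the legal balls be as in Lemma~\ref{balls}.
Let $W\ge1$ be an integer, and put
$$D=17W-1,\qquad \mu=\frac{53W}5-1,\qquad \varepsilon=\frac{\delta}{10^6\cdot5^R}.$$
Note that $\varepsilon$ does not depend on $W$.

For a cubic graph $\Gamma$ we define $\Gamma^W$ as follows.
For each vertex of $\Gamma$ take $6W$ {\em private} vertices.
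For each edge of $\Gamma$ take a set of $W$ vertices, called its {\em port}.
The {\em cell} of a vertex of $\Gamma$ consists of its private vertices and the ports of its three edges.
Two vertices are adjacent if they lie in a common cell.
Private vertices have degree $9W-1$, and port vertices have degree $D$.
One fifth of the vertices are port vertices, so the average degree is $\mu$.

The following definitions apply to a vertex of an arbitrary graph $G$.
It is
\begin{itemize}
\item {\em high} if its degree is at least $9W$;
\item {\em full} if its degree is at least $D-W/10$;
\item {\em low} if it is not high and has at most $3W$ high neighbors;
\item {\em good} if it is full, or if it is low and has at least $3W-W/10$ high neighbors;
\item {\em clean} if it is good and all but at most $W/10$ of its neighbors are good.
\end{itemize}
Consider the auxiliary graph on the full vertices in which two are joined if they have more than $11W$ common neighbors in $G$.
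A {\em node} is the vertex set of a component of this graph with at least $W/2$ and at most $W$ vertices.
Let $Q(G)$ be the graph on the nodes in which two nodes are adjacent if some vertex of one and some vertex of the other have more than $5W$ common neighbors in $G$.

A graph $G$ of maximum degree at most $D$ is {\em admissible} if the following hold.
\begin{enumerate}
\item[(A1)] Every high vertex has at most $5W-1$ neighbors that are not low.
\item[(A2)] $Q(G)$ has maximum degree at most four, and every clean high vertex belongs to a node of degree four.
\item[(A3)] If all nodes within distance $R$ of a node have degree four, then the $R$-ball of $Q(G)$ at that node is legal.
\end{enumerate}

\begin{lemma}\label{rigid}
Let $\Gamma$ be a cubic graph such that every $R$-ball of $L(\Gamma)$ is legal.
If $\Gamma^W$ has a $G$-subdivision, then $G$ is admissible.
\end{lemma}

\begin{pf}
We identify the vertices of $G$ with the branch vertices.
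The paths of $\Gamma^W$ that represent the edges of $G$ are called {\em routes}.
The word ``neighbor'' refers to $G$.

Clearly $G$ has maximum degree at most $D$, and every high vertex is a port vertex.
A route from a private vertex to a port vertex contains one of the $3W$ port vertices of its starting cell.
So every private branch vertex is low.

Let $u$ be a branch vertex in a port.
Its two cells contain $12W$ private vertices and a set $S_u$ of $5W-1$ other port vertices.
Every route from $u$ either ends at one of those private vertices or meets $S_u$.
This proves (A1).
It also shows that if $u$ is full, then all but at most $W/10$ of those $12W$ private vertices are neighbors of $u$.

\medskip\noindent{\bf Claim 1:}
$Q(G)$ is isomorphic to the subgraph of $L(\Gamma)$ induced by the edges whose ports contain at least $W/2$ full vertices.
Each node is the set of full vertices in the corresponding port.

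\noindent{\bf Proof of Claim 1:}
Let $u,v$ be distinct full vertices, and let $z$ be the number of their common neighbors.
These neighbors give $z$ internally disjoint paths of length at least two from $u$ to $v$ in $\Gamma^W$.

If $u$ and $v$ lie in the same port, then $z\ge12W-W/5>11W$.
If they lie in no common cell, then each of the paths has an internal vertex in $S_u$, so $z<5W$.
Finally, assume that they lie in different ports of one cell.
Then $z\ge6W-W/5>5W$.
Each of the paths has an internal vertex that is in $S_u$ or is private to that cell, so $z<11W$.
The claim follows.
$\Box$
\medskip

Since $L(\Gamma)$ is $4$-regular, Claim 1 gives (A3) and the first part of (A2).
For the second part, let $u$ be clean and high.
Then $u$ is full.
Let $B$ be a cell containing $u$.
At least $6W-W/5$ private vertices of $B$ are good neighbors of $u$, and we choose two of them, $x_1$ and $x_2$.

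Each $x_i$ has at least $3W-W/10$ high neighbors.
So its routes to high vertices cover all but at most $W/10$ of the port vertices of $B$.
A port vertex covered for both $x_1$ and $x_2$ lies on two routes, and hence is their common high end.
Thus all but at most $W/5$ of the port vertices of $B$ are high branch vertices.

The routes from $u$ use all but at most $W/10$ of the edges of $\Gamma^W$ at $u$.
So all but at most $W/10$ of these high branch vertices are equal to $u$ or are neighbors of $u$.
Since $u$ is clean, at most $W/10$ of those are not good.
Therefore every port of $B$ contains at least $3W/5$ vertices that are good and high, and hence full.
This holds for both cells containing $u$.
By Claim 1, $u$ belongs to a node of degree four.
\end{pf}

\begin{lemma}\label{count}
Every nonnull admissible graph has average degree at most $\mu$.
If the machine does not halt, then it has average degree at most $\mu-\varepsilon W$.
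\end{lemma}

\begin{pf}
Let $G$ be admissible with $n$ vertices.
Give each vertex a charge equal to its degree, and let every high vertex send $8/15$ to each of its low neighbors.
By (A1), the final charge of a high vertex $v$ is at most
$$\tfrac7{15}\deg(v)+\tfrac8{15}(5W-1)=\mu-\tfrac7{15}(D-\deg(v)).$$
The final charge of a low vertex with $z$ high neighbors is at most
$$9W-1+\tfrac8{15}z=\mu-\tfrac8{15}(3W-z).$$
Every other vertex has charge at most $9W-1=\mu-8W/5$.
So all final charges are at most $\mu$, which proves the first statement.
Moreover, a vertex that is not good has final charge at most $\mu-W/25$.

Assume that the average degree exceeds $\mu-\varepsilon W$.
Then at most $25\varepsilon n$ vertices are not good.
Since all degrees are less than $17W$, at most $171\cdot25\varepsilon n<5000\varepsilon n$ vertices are not clean.
A high vertex has degree at most $(9W-1)+8W$, so at least $(1/5-\varepsilon)n$ vertices are high.
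Hence at least $n/6$ vertices are clean and high.
By (A2), $Q(G)$ has at least $n/(6W)$ nodes.

By (A2) again, a node of degree less than four contains no clean vertex.
So there are at most $10^4\varepsilon n/W$ such nodes.
By (A3), the fraction of the nodes whose $R$-ball is not legal is at most $5^R\cdot6\cdot10^4\varepsilon<\delta$.
By Lemma~\ref{balls}, the machine halts.
\end{pf}

We can now prove the reduction promised in the introduction.

\begin{theorem}\label{reduction}
Given a Turing machine, one can compute a rational $\varepsilon>0$.
Given in addition an integer $W\ge1$, one can compute a rational $x$ and a connected graph $H$ of maximum degree at most $51W-1$ such that the following hold.
\begin{enumerate}
\item If the machine halts, then $c(H)=x$.
\item If the machine does not halt, then $c(H)\le x-\varepsilon W/2$.
\end{enumerate}
\end{theorem}

\begin{pf}
Let $D$, $\mu$ and $\varepsilon$ be as above, and let $R'=10W(R+2)$.
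In any graph, two vertices of a node are at distance at most $2W$, and adjacent nodes are at distance at most $2$.
So whether one of (A1)--(A3) fails at a vertex $v$, or at the node containing $v$, is determined by the $R'$-ball at $v$.
In particular, if a graph of maximum degree at most $D$ is not admissible, then one of its $R'$-balls is not admissible.

Let $\M$ be the set of connected graphs of maximum degree at most $D$ and radius at most $R'$ that are not admissible.
Up to isomorphism this set is finite and computable, and each member has an edge.
Every graph of maximum degree at most $D$ with no subgraph in $\M$ is admissible.
By Lemma~\ref{count}, $\gamma^+(\M,D)\le\mu/2$, and if the machine does not halt, then $\gamma^+(\M,D)\le(\mu-\varepsilon W)/2$.

If the machine halts, let $\Gamma$ be as in Lemma~\ref{balls}.
By Lemma~\ref{rigid}, $\Gamma^W$ contains no subdivision of a member of $\M$.
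So $\gamma^-(\M,D)\ge\mu/2$.

Let $H$ and $s$ be given by Theorem~\ref{transfer}, and put $x=s-1+\mu/2$.
The maximum degree of $H$ is at most $3D+2=51W-1$, and both statements follow.
\end{pf}

For Theorem~\ref{main}, choose $W>4K/\varepsilon$.
Then an estimate of $c(H)$ to within $K$ decides whether the machine halts.
For Theorem~\ref{main bounded}, choose $W=1$ and $\eta=\varepsilon/5$.
This proves both theorems.

\section{Remarks about optimality}\label{sec:remarks}

The error in Theorem~\ref{main} may be allowed to grow with $H$.
The gap in Theorem~\ref{reduction} is linear in $W$, and so is the bound on the maximum degree $\Delta(H)$.
Hence no algorithm estimates $c(H)$ to within $\Delta(H)/\log\Delta(H)$.

Only upper bounds on $c(H)$ are out of reach.
By listing all graphs with no $H$-subdivision, we can compute a sequence of rationals that increases to $c(H)$.
Upper bounds, on the other hand, need not even be provable.
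Apply Theorem~\ref{reduction} with $W=1$ to a machine that searches for a contradiction in ZFC.
We obtain a connected graph $H$ of maximum degree at most $50$ and a rational $x$ such that, provably in ZFC, $c(H)<x$ if and only if ZFC is consistent.
So if ZFC is consistent, then this inequality is true and has no proof in ZFC.

We have not tried to optimize the number $50$.
If $H$ is connected and has maximum degree at most three, then $H$-subdivisions and $H$-minors occur in the same graphs, so $c(H)$ is rational by Theorem~\ref{rational}.
Our proof does not reach maximum degree four.
It also concerns the function $c$ as a whole: it does not exhibit a single graph $H$ for which $c(H)$ is a noncomputable real number, and it says nothing about complete graphs.

\end{document}
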